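\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\motion}{motion}
\DeclareMathOperator{\tr}{tr}

\title{Distance-regular graphs with small motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{distance-regular graph, motion, spectral gap, automorphism group}

\begin{document}

\begin{abstract}
The motion of a graph is the least number of vertices moved by a nonidentity automorphism.
A conjecture of Babai asserts that, Johnson and Hamming graphs aside, primitive distance-regular graphs of diameter \( d \geq 3 \)
have motion linear in the number \( n \) of vertices. Pyber and Skresanov obtained a lower bound of order \( n/d^6 \).
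We prove the conjecture and find the optimal constant for large \( n \): with finitely many exceptions, a distance-regular graph
of diameter at least three and motion less than \( n/2 \) is a Johnson, a Hamming or a Taylor graph.
Taylor graphs other than crown graphs have motion at least \( n/2 - O(n^{3/4}) \).
The classification of finite simple groups is not used.
\end{abstract}

\maketitle

\section{Introduction}

The minimal degree of a permutation group is the least number of points moved by one of its nonidentity elements
(it is infinite for the trivial group). Lower bounds on this parameter have been sought since the time of Jordan and Bochert.
With the help of the classification of finite simple groups, the primitive groups on \( n \) points with minimal degree below \( n/3 \)
were determined by Liebeck and Saxl~\cite{LS}, and those with minimal degree below \( n/2 \) by Guralnick and Magaard~\cite{GM}.

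For a graph \( G \), the minimal degree of \( \Aut(G) \) is called the motion of \( G \) and is denoted by \( \motion(G) \).
Babai~\cite{babai1, babai2} showed that regularity can take the place of symmetry in results of this kind: a strongly regular graph
on \( n \geq 29 \) vertices has motion at least \( n/8 \), unless it or its complement is a Johnson graph, a Hamming graph or a union of cliques.
For larger diameter he proposed the following.
\medskip

\noindent\textbf{Conjecture.} (Babai, see~\cite[Conjecture~6.6]{kivvaJH} and~\cite{PS})
\emph{For some absolute constant \( \gamma > 0 \), every primitive distance-regular graph on \( n \) vertices of diameter at least three,
other than a Johnson or a Hamming graph, has motion at least \( \gamma n \).}
\medskip

Kivva~\cite{kivvaGap, kivvaJH} proved the version of this statement in which \( \gamma \) may depend on the diameter.
He also treated imprimitive graphs, where one more family has to be excluded: the \emph{crown graphs}, that is,
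the graphs \( K_{v,v} \) with a perfect matching deleted. Pyber and Skresanov made the dependence on the diameter polynomial.
To our knowledge, theirs is the strongest bound obtained so far.

\begin{proposition}[\cite{PS}]\label{old}
There is an absolute constant \( C > 0 \) such that every distance-regular graph on \( n \) vertices of diameter \( d \geq 3 \),
other than a Johnson, a Hamming or a crown graph, has motion at least \( Cn/d^6 \).
\end{proposition}

We remove the dependence on \( d \), and reach the threshold \( n/2 \) of Guralnick and Magaard.
A \emph{Taylor graph} is a distance-regular graph of diameter three in which every vertex is at distance three from exactly one vertex.
Taylor graphs are imprimitive, and the bipartite ones are the crown graphs.

\begin{theorem}\label{main}
There is an absolute constant \( n_0 \) with the following property. If \( G \) is a distance-regular graph of diameter at least three
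on \( n \geq n_0 \) vertices, then either \( G \) is a Johnson, a Hamming or a Taylor graph, or
\[ \motion(G) \geq \frac{n}{2}. \]
\end{theorem}

We have not computed \( n_0 \). The constant \( 1/2 \) is optimal even for primitive graphs: the halved \( N \)-cube is primitive for odd \( N \),
and a transposition of two coordinates moves exactly half of its vertices. Taylor graphs are true exceptions, but apart from crown graphs
they miss the bound only narrowly.

\begin{theorem}\label{taylor}
A Taylor graph on \( n \) vertices which is not a crown graph has motion at least \( n/2 - O(n^{3/4}) \).
Infinitely many such graphs have motion less than \( n/2 \).
\end{theorem}

The motion of any graph is at least \( 2 \), so graphs of bounded order affect only the constant, and the two theorems settle Babai's conjecture.

\begin{corollary}\label{conj}
There is an absolute constant \( \gamma > 0 \) such that every distance-regular graph on \( n \) vertices of diameter at least three,
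other than a Johnson, a Hamming or a crown graph, has motion at least \( \gamma n \).
\end{corollary}

The thickness of a group is the largest degree of an alternating group occurring as its section.
By a theorem of Wielandt, in the form given in~\cite[Corollary~6.2]{kivvaJH}, a permutation group on \( n \) points with minimal degree
at least \( \gamma n \) has thickness at most \( (3/\gamma) \log_2 n \). This gives the next statement.

\begin{corollary}\label{thick}
The automorphism groups of the graphs in Corollary~\ref{conj} have thickness \( O(\log n) \).
\end{corollary}

The previous estimate was \( O((\log n)^7) \), and halved cubes show that the new one has the right order.
Pyber and Skresanov~\cite{PS} also found a base of size \( O((\log n)^9) \) for \( \Aut(G) \) when \( G \) is primitive, is not a Johnson or a Hamming graph,
and \( \Aut(G) \) is edge-transitive on \( G \) and on its distance-2 graph. Their argument uses Proposition~\ref{old} only through the thickness,
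so Corollary~\ref{thick} lowers the exponent \( 9 \) to \( 3 \).

Let us describe the proof of Theorem~\ref{main}. As in~\cite{PS}, we count the edges leaving the support of an automorphism.
If the support has fewer than \( n/2 \) vertices, this shows that the spectral gap is less than \( 2\max\{\lambda, \mu\} \),
which is a refinement of Babai's spectral bound~\cite[Proposition~12]{babai1}. The diameter does not appear in this inequality.
We exploit it through the Euclidean representation attached to the second largest eigenvalue, a tool whose use on quadrangles and neighborhood graphs
goes back to Terwilliger~\cite{ter85, ter86}. From Kivva~\cite{kivvaJH} we take the idea of using the absence of graphs with smallest eigenvalue just below \( -2 \).
The passage to geometric graphs in Subsection~\ref{sGeom} follows~\cite{kivvaGap, PS}.

There are two main new ingredients. For \( \mu \geq 2 \), a three-dimensional cube in \( G \) forces the spectral gap to be either exactly \( \lambda + 2 \)
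or at least \( 2\lambda + 6 - \mu \) (Lemma~\ref{cube}). The first alternative is covered by a classical theorem, so Kivva's approximate characterizations
of Johnson and Hamming graphs are not needed. For \( \mu = 1 \), we sort the vertices according to how far they are moved, and show that these layers
grow too quickly unless every path of length three lies in a unique hexagon.

Section~\ref{prel} collects known results and some general inequalities. Theorem~\ref{main} is proved in Section~\ref{sOne} for \( \mu = 1 \)
and in Section~\ref{sTwo} for \( \mu \geq 2 \). Section~\ref{sTaylor} contains the proof of Theorem~\ref{taylor}.

\section{Preliminaries}\label{prel}

\subsection{Distance-regular graphs}

Throughout this section \( G \) is a distance-regular graph with vertex set \( V \) of size \( n \), diameter \( d \geq 3 \) and valency \( k \geq 3 \).
We write \( x \sim y \) for adjacency, \( d(x, y) \) for distance, \( \Gamma_i(x) \) for the set of vertices at distance \( i \) from \( x \),
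and \( G(x) \) for the graph induced on \( \Gamma_1(x) \). A vertex of \( \Gamma_i(x) \) has \( c_i \), \( a_i \) and \( b_i \) neighbors in
\( \Gamma_{i-1}(x) \), \( \Gamma_i(x) \) and \( \Gamma_{i+1}(x) \), respectively. The sequence \( b_i \) is nonincreasing and \( c_i \) is nondecreasing.
The numbers \( k_i = |\Gamma_i(x)| \) satisfy \( k_{i+1}c_{i+1} = k_i b_i \) and \( k_2 \geq k \); see~\cite{BCN} for these and other standard facts. Put
\[ \lambda = a_1, \qquad \mu = c_2, \qquad q = \max\{\lambda, \mu\}, \]
so that distinct vertices have at most \( q \) common neighbors. The \emph{head} \( h \) is the largest \( i \) with \( (c_i, b_i) = (c_1, b_1) \).
A \emph{quadrangle} is an induced \( 4 \)-cycle.

Let \( A \) be the adjacency matrix, \( \theta \) its second largest eigenvalue and \( \theta_{\min} \) its smallest eigenvalue.
The \emph{spectral gap} is \( \sigma = k - \theta \).

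\begin{proposition}\label{known}
The following statements hold.
\begin{enumerate}
\item \textup{(Hiraki and Koolen~\cite{HK})} \( d \leq k^3 h \).
\item \textup{(Terwilliger~\cite{ter85}, \cite[Corollary~5.2.2]{BCN})} If \( G \) contains a quadrangle, then \( d \leq 2k/(\lambda + 2) \).
\item \textup{(Park, Koolen and Markowsky~\cite{PKM})} For every \( C \), only finitely many distance-regular graphs have \( k \geq 3 \), \( d \geq 6 \) and \( k_2 \leq Ck \).
\item \textup{(Godsil~\cite{godsil88}, \cite[Proposition~4.4.8 and Theorem~5.3.2]{BCN})} Every eigenvalue of \( G \) other than \( \pm k \) has multiplicity at least \( \sqrt{k} \).
\end{enumerate}
\end{proposition}

Part~(4) implies that dense distance-regular graphs are quasirandom.

\begin{lemma}\label{dense}
Suppose that \( n \leq Ck \). Put \( v = n/2 \) if \( G \) is bipartite and \( v = n \) otherwise. Then \( \sigma = k - O(k^{3/4}) \) and
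\( q = k^2/v + O(k^{3/4}) \), where the implied constants depend only on \( C \).
\end{lemma}
\begin{proof}
Since \( \tr A^2 = nk \), every eigenvalue \( \xi \neq \pm k \) satisfies \( \sqrt{k}\, \xi^2 \leq nk \), so \( \xi = O(k^{3/4}) \).
Fix a vertex \( x \). Let \( W \) be its color class if \( G \) is bipartite, and let \( W = V \) otherwise.
The diagonal of \( A^4 \) is constant, so, counting eigenvalues with multiplicity,
\[ \sum_{y \in W} \Bigl( (A^2)_{xy} - \frac{k^2}{v} \Bigr)^2 = (A^4)_{xx} - \frac{k^4}{v} = \frac{1}{n} \sum_{\xi \neq \pm k} \xi^4 = O(k^{5/2}). \]
At least \( k \) of the entries \( (A^2)_{xy} \) on the left are equal to \( \mu \). The same holds for \( \lambda \) unless \( G \) is bipartite,
in which case \( \lambda = 0 \). The estimate for \( q \) follows.
\end{proof}

We use two classification theorems. The first is due to Terwilliger and Neumaier.

\begin{proposition}[{\cite[Theorem~4.4.11]{BCN}}]\label{TN}
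If \( \mu \geq 2 \) and \( \theta = b_1 - 1 \), then \( G \) is a Hamming, a Doob or a locally Petersen graph \( (\mu = 2) \),
a Johnson graph \( (\mu = 4) \), a halved cube \( (\mu = 6) \) or the Gosset graph \( (\mu = 10) \).
\end{proposition}

Locally Petersen graphs and the Gosset graph have bounded valency, Doob graphs have \( \lambda = 2 \), and halved cubes have \( \lambda = O(\sqrt{k}) \).
The second theorem combines results of Cameron, Goethals, Seidel and Shult~\cite{CGSS} and of Bussemaker and Neumaier~\cite{BN}.

\begin{proposition}[{\cite[Theorems~3.12.2 and~3.12.5]{BCN}}]\label{linegr}
A connected regular graph with more than \( 28 \) vertices and smallest eigenvalue greater than \( -2.006 \) is a cocktail party graph,
or the line graph \( L(R) \) of a connected graph \( R \) which is regular or bipartite semiregular.
\end{proposition}

\subsection{Geometric graphs}\label{pGeom}

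By the Delsarte bound, a clique of \( G \) has at most \( 1 - k/\theta_{\min} \) vertices.
The graph is \emph{geometric} if its edges can be partitioned into cliques of this size, called \emph{lines}.
In that case every vertex is on \( m = -\theta_{\min} \geq 2 \) lines, and each line has \( s + 1 \) vertices, where \( k = ms \).

The following facts about geometric graphs can be found in~\cite{BHK} and~\cite[Section~4]{KB}. Every vertex \( x \) is at distance at most \( d - 1 \) from every line \( \ell \).
If \( d(x, \ell) = i \), then the number \( \psi_i \) of vertices of \( \ell \) at distance \( i \) from \( x \) depends only on \( i \), and \( 1 \leq \psi_i \leq s \).
If \( d(x, y) = i \), then the number \( \tau_i \) of lines through \( y \) at distance \( i - 1 \) from \( x \) also depends only on \( i \). We have \( \tau_2 \geq \psi_1 \) and
\begin{equation}\label{geo}
c_i = \tau_i \psi_{i-1} \quad (1 \leq i \leq d), \qquad b_i = (m - \tau_i)(s + 1 - \psi_i) \quad (0 \leq i < d).
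\end{equation}

\begin{lemma}[{cf.~\cite[Lemma~4.2]{KB}}]\label{geoquad}
If \( G \) is geometric and \( \mu \geq 2 \), then every path \( x, z, y \) with \( d(x, y) = 2 \) lies in a quadrangle.
\end{lemma}
\begin{proof}
From \( \tau_2 \psi_1 \geq 2 \) and \( \tau_2 \geq \psi_1 \) we get \( \tau_2 \geq 2 \). So some line \( \ell \) through \( y \) avoids \( z \) and contains
\( \psi_1 \) neighbors of \( x \). One of the \( \psi_1 \) neighbors of \( z \) on \( \ell \) is \( y \), hence some neighbor of \( x \) on \( \ell \) is not adjacent to \( z \).
\end{proof}

\begin{proposition}\label{criteria}
The following statements hold.
\begin{enumerate}
\item \textup{(Metsch~\cite{metsch}, as formulated in~\cite[Section~2.1]{PS})} If \( \lambda^2 \geq 4k\mu \), then \( G \) has a clique with at least \( \lambda/2 \) vertices.
\item \textup{(Koolen and Bang~\cite[Theorem~5.3]{KB})} If \( \lambda > \lceil -\theta_{\min} \rceil^2 \mu \), then \( G \) is geometric.
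\end{enumerate}
\end{proposition}

\subsection{The Euclidean representation}

Let \( u_0 = 1, u_1, \dots, u_d \) be the standard sequence of \( \theta \), defined by \( c_i u_{i-1} + a_i u_i + b_i u_{i+1} = \theta u_i \).
It changes sign exactly once~\cite[Corollary~4.1.2]{BCN}. Since \( \sum_j k_j u_j = 0 \) and
\( k_i b_i (u_i - u_{i+1}) = \sigma \sum_{j \leq i} k_j u_j \), it is strictly decreasing, and \( u_d < 0 \). Put
\[ \rho_i = \frac{k(1 - u_i)}{\sigma}, \qquad \Delta_i = \rho_{i+1} - \rho_i, \]
so that \( 0 = \rho_0 < 1 = \rho_1 < \rho_2 < \dots < \rho_d \). The matrix \( (u_{d(x,y)}) \) is a positive multiple of the projection onto the \( \theta \)-eigenspace.
Hence there are vectors \( \hat{x} \), \( x \in V \), in a Euclidean space with
\[ \|\hat{x}\|^2 = \frac{k}{2\sigma}, \qquad \|\hat{x} - \hat{y}\|^2 = \rho_{d(x,y)}. \]
In particular, distinct vertices are mapped to points at least \( 1 \) apart. The recurrence for \( u_i \) becomes
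\begin{equation}\label{rec}
b_i \Delta_i - c_i \Delta_{i-1} = k - \sigma \rho_i \qquad (0 \leq i \leq d),
\end{equation}
where \( c_0 \Delta_{-1} \) and \( b_d \Delta_d \) are read as zero. The triangle inequality and \( \sigma \rho_d > k \) give
\begin{equation}\label{gap}
\rho_i \leq i^2, \qquad \sigma \geq k/d^2.
\end{equation}
(A bound of the same order was derived in~\cite{PS} from Cheeger's inequality.) Define \( \eta = 2 - \rho_2 \). By~\eqref{rec} with \( i = 1 \),
\begin{equation}\label{eta}
\eta = \frac{\sigma - \lambda - 2}{b_1},
\end{equation}
so \( \eta = 0 \) if and only if \( \theta = b_1 - 1 \). For neighbors \( y, z \) of a vertex \( x \) we have
\begin{equation}\label{gram}
\langle \hat{y} - \hat{x}, \hat{z} - \hat{x} \rangle =
\begin{cases}
1, & \text{if } y = z,\\
1/2, & \text{if } y \sim z,\\
\eta/2, & \text{otherwise.}
\end{cases}
\end{equation}

For \( l \geq 1 \), call a quadruple \( (x, y, x', y') \) an \emph{\( l \)-rectangle} if
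\[ x \sim y, \quad x' \sim y', \quad d(x, x') = d(y, y') = l, \quad d(x, y') = d(y, x') = l + 1. \]
Thus a \( 1 \)-rectangle is a quadrangle.

\begin{lemma}\label{rect}
If \( (x, y, x', y') \) is an \( l \)-rectangle, then
\[ \|(\hat{y} - \hat{x}) - (\hat{y}' - \hat{x}')\|^2 = 2(1 - \Delta_l) \quad \text{and} \quad \sigma \geq (\lambda + 1)/l^2. \]
\end{lemma}
\begin{proof}
The unit vectors \( \hat{y} - \hat{x} \) and \( \hat{y}' - \hat{x}' \) have inner product \( \Delta_l \). This gives the equality, and also \( \Delta_l \leq 1 \).
By~\eqref{rec}, \( \sigma \rho_l \geq k - b_l \geq k - b_1 = \lambda + 1 \), and it remains to use~\eqref{gap}.
\end{proof}

\begin{lemma}\label{bessel}
For \( 1 \leq l \leq d \) we have \( k - b_l \leq 2l^2 (\lambda + 2 + k \max\{\eta, 0\}) \).
\end{lemma}
\begin{proof}
Let \( d(x, y) = l \), and let \( Z \) consist of the \( k - b_l \) neighbors \( z \) of \( x \) with \( d(z, y) \leq l \). For each of them
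\( \langle \hat{z} - \hat{x}, \hat{y} - \hat{x} \rangle = (1 + \rho_l - \rho_{d(z,y)})/2 \geq 1/2 \). By the Cauchy--Schwarz inequality and~\eqref{gram},
\[ \frac{|Z|^2}{4} \leq \rho_l \Bigl\| \sum_{z \in Z} (\hat{z} - \hat{x}) \Bigr\|^2 \leq l^2 |Z| \Bigl( 1 + \frac{\lambda}{2} + \frac{k \max\{\eta, 0\}}{2} \Bigr). \qedhere \]
\end{proof}

\subsection{Fixed points and the spectral gap}

Given a nonidentity automorphism \( g \) of \( G \), we write \( S \) for the set of moved vertices, \( F \) for the set of fixed vertices,
and \( e \) for the number of edges between \( S \) and \( F \). A fixed vertex is adjacent to \( x \) if and only if it is adjacent to \( x^g \).

\begin{lemma}\label{fixed}
We have \( \sigma |S| |F| / n \leq e \leq q|S| \), and so \( |F|/n \leq q/\sigma \). If \( |S| < n/2 \), then
\begin{equation}\label{key}
\sigma < 2e/|S| \leq 2q,
\end{equation}
and some fixed vertex has fewer than \( q \) moved neighbors.
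\end{lemma}
\begin{proof}
Let \( \chi \) be the characteristic vector of \( S \). Its component orthogonal to the constants has squared length \( |S||F|/n \), hence
\( e = \chi^T (kI - A) \chi \geq \sigma |S||F|/n \). The fixed neighbors of \( x \in S \) are common neighbors of \( x \) and \( x^g \), hence \( e \leq q|S| \).
If \( |S| < n/2 \), then \( |F|/n > 1/2 \) and \( e < q|F| \), which gives the remaining claims.
\end{proof}

\section{Proof of Theorem~\ref{main} for \( \mu = 1 \)}\label{sOne}

The following setting is used in this section and the next one. Suppose that Theorem~\ref{main} is false.
Then there is a sequence of distance-regular graphs \( G \) with \( d \geq 3 \) and \( n \to \infty \), none of them a Johnson, a Hamming or a Taylor graph,
each with a nonidentity automorphism \( g \) such that \( |S| < n/2 \). Cycles have motion at least \( n - 2 \), so \( k \geq 3 \).
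All asymptotic notation refers to this sequence and is uniform in the choice of vertices. A vector is \( o(1) \) if its length tends to zero.
We pass to subsequences and discard initial terms without further mention.

In this section \( \mu = 1 \). Then every edge lies in a unique maximal clique, which we call a line, and every \( 4 \)-cycle lies in a line.
Lines have \( s + 1 \) vertices, where \( s = \lambda + 1 \), and each vertex is on \( t + 1 \geq 2 \) lines. Thus \( k = s(t+1) \) and \( b_1 = st \geq \max\{k/2, 2\} \).

Let \( S_l = \{ x \in V \mid d(x, x^g) = l \} \), and let \( B \subseteq S_1 \cup S_2 \) be the set of moved vertices which have a fixed neighbor.

\begin{lemma}\label{six}
We have \( \sigma < 6 \).
\end{lemma}
\begin{proof}
Let \( B_1 = B \cap S_1 \) and \( x \in B_1 \). The line through \( x \) and \( x^g \) contains all fixed neighbors of \( x \), and therefore is invariant under \( g \).
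Let \( \ell \) be one of the other \( t \) lines through \( x \). Then \( \ell \subseteq S \) and \( x^g \notin \ell \).
If \( \ell \) contained another vertex \( y \in B_1 \), then also \( y^g \notin \ell \), and \( x, y, y^g, x^g \) would be a \( 4 \)-cycle not lying in a line.
So there are \( t|B_1| \) distinct lines inside \( S \), whence \( t(s+1)|B_1| \leq (t+1)|S| \).

A vertex of \( B_1 \) has at most \( s - 1 \) fixed neighbors, and any other moved vertex has at most one.
Thus \( e \leq (s-1)|B_1| + |S| \leq 3|S| \), and~\eqref{key} applies.
\end{proof}

Call a walk \( x_0, x_1, \dots \) \emph{reduced} if its consecutive edges lie on different lines. A reduced walk has \( st \) reduced extensions by one step.
Since \( b_i = st \) and \( c_i = 1 \) for \( 1 \leq i \leq h \), induction shows that reduced walks of length at most \( h + 1 \) are geodesics,
and that those of length at most \( h \) are the only geodesics between their ends.

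\begin{lemma}\label{head}
We have \( h = O(1) \), \( d = O(k^3) \) and \( k, d \to \infty \).
\end{lemma}
\begin{proof}
Suppose that \( h \geq 2 \) and put \( j = \lfloor h/2 \rfloor - 1 \). For \( x \in B \) choose a fixed neighbor \( f \).
The reduced walks \( f, x, \dots, z \) of length \( j + 1 \) have \( (st)^j \) distinct ends \( z \). For each of them consider the walk
\[ z, \dots, x, f, x^g, \dots, z^g, \]
from which \( f \) is omitted if \( x \sim x^g \). It is reduced and has length \( 2j + 1 \) or \( 2j + 2 \), so it is the only geodesic from \( z \) to \( z^g \).
Hence \( z \in S \), and \( z \) determines \( x \). Therefore \( (st)^j |B| \leq |S| \).

As \( e \leq k|B| \), inequalities~\eqref{gap} and~\eqref{key} give \( (st)^j < 2d^2 \). Since \( st \geq \sqrt{k} \), Proposition~\ref{known}~(1) yields
\( k^{j/2} < 2k^6 h^2 \). With \( k \geq 3 \) this bounds \( h \). Now \( d = O(k^3) \), so \( n \to \infty \) forces \( k \to \infty \). Finally, \( d^2 \geq k/\sigma > k/6 \).
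\end{proof}

\begin{lemma}\label{sleqt}
We have \( s \leq t \), and so \( s \leq \sqrt{k} \).
\end{lemma}
\begin{proof}
Suppose that \( s > t \). Then \( s \to \infty \), and by Lemmas~\ref{rect}, \ref{six} and~\ref{head} there are no \( h \)-rectangles and no \( (h+1) \)-rectangles.
Let \( M \) be the vertex-line incidence matrix. There are fewer lines than vertices, so the positive semidefinite matrix \( MM^T = A + (t+1)I \) is singular.
Hence \( \theta_{\min} = -t-1 \), and \( G \) is geometric with \( m = t + 1 \).

Take a reduced walk \( x, x_0, \dots, y_0, y \) of length \( h + 2 \), and let \( \ell \) and \( \ell' \) be the lines containing its first and last edges.
For \( v \in \ell \setminus \{x_0\} \) and \( w \in \ell' \setminus \{y_0\} \) we have
\[ d(x_0, y_0) = h, \qquad d(x_0, w) = d(v, y_0) = h + 1. \]
In particular, \( \psi_h = 1 \). Moreover \( d(v, w) \neq h \), because \( (x_0, v, y_0, w) \) is not an \( h \)-rectangle.
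So the \( s \times s \) matrix \( (d(v, w)) \) has entries \( h + 1 \) and \( h + 2 \) only, and each row and each column has exactly \( \psi_{h+1} - 1 < s \) entries \( h + 1 \).
If \( \psi_{h+1} \geq 2 \), then its rows are not all equal, and two different rows contain a submatrix
\( \left( \begin{smallmatrix} h+1 & h+2 \\ h+2 & h+1 \end{smallmatrix} \right) \) up to the order of columns. This is an \( (h+1) \)-rectangle.

Hence \( \psi_{h+1} = 1 \) and \( d(x, y) = h + 2 \). Thus all reduced walks of length \( h + 2 \) are geodesics, and \( b_{h+1} = st \).
Now~\eqref{geo} gives \( \tau_{h+1} = 1 \) and \( c_{h+1} = 1 \), against the definition of \( h \).
\end{proof}

By Lemma~\ref{six} and~\eqref{eta} we have \( \eta < 8/k \), so Lemma~\ref{bessel} gives
\begin{equation}\label{bl}
k - b_l = O(s) \qquad (1 \leq l \leq 26).
\end{equation}

\begin{lemma}\label{tworect}
We have \( s = O(1) \), and \( G \) contains a \( 2 \)-rectangle.
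\end{lemma}
\begin{proof}
Let \( y \in S_l \), where \( 1 \leq l \leq 26 \). All but at most \( 2(k - b_l) = O(s) \) neighbors \( z \) of \( y \) satisfy \( d(z, y^g) = d(z^g, y) = l + 1 \).
Such a neighbor lies in \( S_l \cup S_{l+1} \cup S_{l+2} \), and if it lies in \( S_l \), then \( (y, z, y^g, z^g) \) is an \( l \)-rectangle.
So \( y \) has \( O(s) \) neighbors in \( \bigcup_{i < l} S_i \), and in the absence of \( l \)-rectangles it has \( k - O(s) \) neighbors in \( S_{l+1} \cup S_{l+2} \).
Counting edges, we find that if \( l \leq 24 \) and there are no \( l \)-rectangles, then
\[ |S_l| = O(s/k) \cdot (|S_{l+1}| + |S_{l+2}|). \]

Let \( j \leq 12 \) and suppose that there are no \( l \)-rectangles with \( l \leq 2j \). Iterating the last estimate gives \( |S_1| + |S_2| = O((s/k)^j) |S| \).
Since \( e \leq s(|S_1| + |S_2|) \), inequality~\eqref{key} implies
\begin{equation}\label{decay}
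\sigma = O\bigl( s (s/k)^j \bigr).
\end{equation}
For \( j = 12 \) this says that \( \sigma = O(k^{-11/2}) \), which contradicts \( \sigma \geq k/d^2 \) and \( d = O(k^3) \).
So there is an \( l \)-rectangle with \( l \leq 24 \), and Lemma~\ref{rect} gives \( s \leq 24^2 \sigma \).
Hence \( s \) is bounded and \( \sigma \) is bounded away from zero. Then~\eqref{decay} fails for \( j = 1 \) as well.
There are no \( 1 \)-rectangles because \( \mu = 1 \), so there is a \( 2 \)-rectangle.
\end{proof}

\begin{lemma}\label{hexagon}
We have \( a_1 = a_2 = 0 \) and \( c_3 = 2 \).
\end{lemma}
\begin{proof}
A \( 2 \)-rectangle \( (x, y, x', y') \) provides two geodesics from \( x \) to \( y' \), so \( c_3 \geq 2 \).
By~\eqref{bl}, the numbers \( k - b_1 \), \( k - b_2 \) and \( a_2 \) are bounded, and~\eqref{rec} shows that \( \Delta_1, \Delta_2 \to 1 \).

Fix a vertex \( x \) and let \( v \in \Gamma_2(x) \). Say that a neighbor \( y \) of \( x \) is \emph{admissible} for \( v \) if \( d(y, v) = 3 \) and no neighbor of \( v \)
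lies in \( \Gamma_2(x) \cap \Gamma_2(y) \). At most \( k - b_2 + a_2^2 = O(1) \) neighbors of \( x \) are not admissible.
Let \( y \) be admissible. One of the \( c_3 \) neighbors of \( v \) in \( \Gamma_2(y) \) is adjacent to \( x \). Each of the other \( c_3 - 1 \), say \( w \), lies in \( \Gamma_3(x) \),
so that \( (x, y, v, w) \) is a \( 2 \)-rectangle. By Lemma~\ref{rect},
\[ \hat{w} = \hat{v} + \hat{y} - \hat{x} + o(1). \]
This determines \( w \), hence \( c_3 = 2 \).

Suppose that \( a_2 > 0 \). Take adjacent \( v_1, v_2 \in \Gamma_2(x) \) and a vertex \( y \) admissible for both, and let \( w_1, w_2 \in \Gamma_3(x) \) be as above.
Then \( \|\hat{w}_1 - \hat{w}_2\| \to 1 \), and as \( \rho_2 \to 2 \), the vertices \( w_1 \) and \( w_2 \) are adjacent. The \( 4 \)-cycle \( v_1, v_2, w_2, w_1 \) lies in a line,
so \( \hat{w}_1 - \hat{v}_1 \) and \( \hat{w}_2 - \hat{v}_2 \) are opposite edges of a regular tetrahedron, and are orthogonal.
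This is impossible, since both equal \( \hat{y} - \hat{x} + o(1) \). Thus \( a_2 = 0 \). Finally, the line joining \( v \) to a neighbor of \( x \) shows that \( a_2 \geq s - 1 = a_1 \).
\end{proof}

Now \( q = 1 \), and every path of length three is one of exactly two geodesics between its ends. These two geodesics have no inner vertex in common.

Let \( F_0 \) be the set of fixed vertices without moved neighbors. We claim that \( F_0 \) contains no edge.
Suppose that \( x, y \in F_0 \) are adjacent, and let \( x, y, z, w \) be any path. Let \( x, x', w', w \) be the second geodesic from \( x \) to \( w \).
The path \( x', x, y, z \) is fixed pointwise, hence so is the second geodesic \( x', w', w, z \) between its ends. Thus \( w \) is fixed, and so \( z \in F_0 \).
Repeating this argument and using connectivity we obtain \( F_0 = V \), which is absurd.

Each vertex of \( F_0 \) therefore has \( k \) neighbors in \( F \setminus F_0 \), so \( |F \setminus F_0| \geq |F|/2 \).
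Each vertex of \( F \setminus F_0 \) has at least two moved neighbors. Hence \( e \geq |F| > |S| \), in contradiction with Lemma~\ref{fixed}.
This completes the case \( \mu = 1 \).

\section{Proof of Theorem~\ref{main} for \( \mu \geq 2 \)}\label{sTwo}

We keep the sequence introduced at the start of Section~\ref{sOne}, and now assume that \( \mu \geq 2 \).
Then \( h = 1 \), so \( k \to \infty \) by Proposition~\ref{known}~(1). We may assume that \( \lambda/k \) and \( \mu/k \) converge,
and we split the argument according to which of the limits vanish. Two of the three cases rely on the lemmas of the next subsection.

\subsection{Squares and cubes}

Call a path \( x, z, y \) with \( d(x, y) = 2 \) \emph{good} if it lies in a quadrangle, and \emph{bad} otherwise.

\begin{lemma}\label{square}
Suppose that \( \eta \to 0 \), and let \( x, z, y, w \) be a quadrangle, in this cyclic order. Then:
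\begin{enumerate}
\item \( \eta \geq 0 \) and \( \hat{x} + \hat{y} = \hat{z} + \hat{w} + o(1) \), so any three vertices of a quadrangle determine the fourth;
\item every common neighbor of \( x \) and \( y \) other than \( z \) and \( w \) is adjacent to both \( z \) and \( w \);
\item exactly \( b_2 \) neighbors of \( y \) are at distance two from both \( z \) and \( w \), and \( b_2 = k - 2\lambda + \mu - 4 \).
\end{enumerate}
\end{lemma}
\begin{proof}
The vector \( p = \hat{x} + \hat{y} - \hat{z} - \hat{w} \) has squared length \( 4 - 2\rho_2 = 2\eta \), which proves~(1).
Let \( v \sim y \) and \( v \neq z, w \). Then
\[ \rho_{d(v,x)} + 1 - \rho_{d(v,z)} - \rho_{d(v,w)} = -2 \langle \hat{v}, p \rangle = -2 \langle \hat{v} - \hat{y}, p \rangle - \eta = o(1). \]
Here \( d(v, z), d(v, w) \in \{1, 2\} \) and \( \rho_2 \to 2 \). Also \( d(v, x) \leq 3 \), and \( d(v, x) \leq 2 \) if \( v \) is adjacent to \( z \) or \( w \). It follows that
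\[ d(v, x) = d(v, z) + d(v, w) - 1. \]
This proves~(2) and the first part of~(3). It also shows that among the \( k - 2 \) vertices \( v \), exactly \( \mu - 2 \) are adjacent to both \( z \) and \( w \).
Each of \( z, w \) is adjacent to \( \lambda \) of them, so \( b_2 = k - 2 - 2\lambda + (\mu - 2) \).
\end{proof}

By part~(2), if \( \eta \to 0 \), then nonadjacent vertices \( x, y \) of \( G(z) \) have \( \mu - 2 \) common neighbors in \( G(z) \) when the path \( x, z, y \) is good,
and \( \mu - 1 \) when it is bad.

\begin{lemma}\label{cube}
Suppose that \( \eta \to 0 \), and that for all adjacent \( x \) and \( z \) fewer than \( b_2/3 \) paths \( x, z, y \) are bad.
Then either \( \theta = b_1 - 1 \) or \( \sigma \geq 2\lambda + 6 - \mu \).
\end{lemma}
\begin{proof}
Since \( b_1 \geq b_2 \), there is a good path, and hence a quadrangle \( v_\emptyset, v_1, v_{12}, v_2 \). By Lemma~\ref{square}~(3), the vertex \( v_\emptyset \) has \( b_2 \)
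neighbors \( v_3 \) at distance two from \( v_1 \) and \( v_2 \). For more than \( b_2/3 \) of them, the paths \( v_1, v_\emptyset, v_3 \) and \( v_2, v_\emptyset, v_3 \) are both good.
Complete these paths to quadrangles by vertices \( v_{13} \) and \( v_{23} \). By Lemma~\ref{square}~(1), the map \( v_3 \mapsto v_{13} \) is injective,
and \( \|\hat{v}_{12} - \hat{v}_{13}\|^2 \to 2 \), so that \( d(v_{12}, v_{13}) = 2 \). We can therefore choose \( v_3 \) so that the path \( v_{12}, v_1, v_{13} \) is good too.
Complete it to a quadrangle by \( v_{123} \).

For all \( I \subseteq \{1, 2, 3\} \) we now have
\[ \hat{v}_I = \hat{v}_\emptyset + \sum_{i \in I} (\hat{v}_i - \hat{v}_\emptyset) + o(1). \]
By~\eqref{gram}, \( \|\hat{v}_I - \hat{v}_J\|^2 = |I \mathbin{\triangle} J| + o(1) \). So \( v_I \sim v_J \) whenever \( |I \mathbin{\triangle} J| = 1 \).
This gives \( d(v_I, v_J) \leq |I \mathbin{\triangle} J| \) for all \( I, J \), and the values of \( \rho_1 \) and \( \rho_2 \) force equality. Consequently
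\[ 0 \leq \Bigl\| \sum_I (-1)^{|I|} \hat{v}_I \Bigr\|^2 = 12\rho_1 - 12\rho_2 + 4\rho_3, \]
that is, \( \Delta_2 \geq 1 - 2\eta \).

On the other hand, use~\eqref{rec} with \( i = 2 \), the relation \( \sigma = \lambda + 2 + \eta b_1 \), and the value of \( b_2 \) from Lemma~\ref{square}. This gives
\[ b_2 \Delta_2 = k - \sigma(2 - \eta) + \mu(1 - \eta) = b_2 + \eta(\sigma - \mu - 2b_1). \]
Since \( b_1 - b_2 = \lambda + 3 - \mu \), we obtain
\[ 0 \leq b_2 (\Delta_2 - 1 + 2\eta) = \eta(\sigma - 2\lambda - 6 + \mu). \]
As \( \eta \geq 0 \), the lemma follows.
\end{proof}

\subsection{The case \( k = O(\mu) \)}

Here the ratios \( k_{i+1}/k_i \leq k/\mu \), \( i \geq 1 \), are bounded. By Proposition~\ref{known}~(3), \( d \leq 5 \), and so \( n = O(k) \).
Let \( v \), \( x \) and \( W \) be as in Lemma~\ref{dense} and its proof. That lemma and~\eqref{key} give \( v \leq 2k + o(k) \).
Note that the neighborhoods of all vertices of \( W \) lie in one set of size \( v \).

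Suppose first that \( G \) is not a bipartite graph of diameter three. Then some \( y \in W \) has \( d(x, y) \geq 3 \).
The neighborhoods of \( x \) and \( y \) are disjoint, so \( v \geq 2k \) and \( q \leq k/2 + o(k) \).
Two such vertices \( y \) would have their neighborhoods inside a set of size \( v - k = k + o(k) \), and would share \( k - o(k) \) neighbors. Hence \( y \) is unique.

If \( G \) is not bipartite, this means that it is a Taylor graph, which is excluded. So \( G \) is bipartite and \( k_4 = 1 \).
We cannot have \( d = 5 \), since then \( k_5 k = k_4 b_4 < k \). Thus \( d = 4 \) and \( \Gamma_3(x) = \Gamma_1(y) \), whence \( v = 2k \), \( k_2 = 2k - 2 \) and \( \mu = k/2 \).
In particular, \( v = 4(k - \mu) \).

We are left with bipartite graphs which satisfy \( v \leq 4(k - \mu) \) or \( d = 3 \). As \( g \) has a fixed vertex, it preserves the two color classes.
If it moves a vertex \( z \), then it moves all vertices adjacent to exactly one of \( z \) and \( z^g \). There are at least \( 2(k - \mu) > 0 \) of these, and they lie in the other class.
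So \( g \) moves at least \( 2(k - \mu) \) vertices in each class, and \( |S| < v \) implies \( v > 4(k - \mu) \).

Therefore \( d = 3 \), and \( G \) is the incidence graph of a symmetric design. For these graphs the desired bound is a theorem of Feit~\cite{feit}; we include a short proof.
We have \( \mu(v - 1) = k(k - 1) \) and \( \theta^2 = k - \mu \). Since \( G \) is not a crown graph, the incidence graph of the complementary design is also distance-regular of diameter three.
It has the same value of \( k - \mu \) and admits \( g \), so we may assume that \( k \leq v/2 \). Now
\[ (v - 2k)^2 = v(v - 4\theta^2) + 4\theta^2 \geq 4\theta^2, \]
so \( k + \theta \leq v/2 \). As \( \mu v = k^2 - \theta^2 \), Lemma~\ref{fixed} gives
\[ \frac{|F|}{n} \leq \frac{\mu}{k - \theta} = \frac{k + \theta}{v} \leq \frac{1}{2}, \]
a contradiction.

\subsection{The case \( \mu = o(k) \), \( k = O(\lambda) \)}\label{sGeom}

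By Proposition~\ref{criteria}~(1) and the Delsarte bound, \( \theta_{\min} \) is bounded, and by Proposition~\ref{criteria}~(2) the graph is geometric.
We use the notation of Subsection~\ref{pGeom}. By Lemma~\ref{geoquad} there are no bad paths, and by Proposition~\ref{known}~(2) the diameter is bounded.
We may assume that \( m \), \( d \) and all \( \tau_i \) are constant, and that the bounded quantities \( \psi_i/s \) and \( \Delta_i \) converge.
Since \( \psi_1 \leq \mu = o(s) \), formula~\eqref{geo} gives
\[ b_1 = (m - 1)s + o(s), \qquad \lambda = s + o(s). \]

\begin{lemma}\label{upper}
We have \( \sigma \leq (2 - 1/m)s + O(1) \).
\end{lemma}
\begin{proof}
A clique not contained in a line meets every line in at most \( \psi_1 \) vertices, so it has at most \( m\psi_1 = o(s) \) vertices.
Hence the lines are the only cliques of size \( s + 1 \), and \( g \) permutes them.

A line which is not invariant under \( g \) has at most one fixed vertex, so such lines contain at most \( m|S| \) edges between \( S \) and \( F \) in total.
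For an invariant line \( \ell \) put \( p_\ell = |\ell \cap S| \), and let \( P = \sum p_\ell \). A moved vertex is on at most one invariant line, so \( P \leq |S| \).
There are \( nm/(s+1) \) lines in all, and the Cauchy--Schwarz inequality gives
\[ \sum p_\ell (s + 1 - p_\ell) \leq (s+1) \Bigl( P - \frac{P^2}{nm} \Bigr) \leq (s+1)|S| \Bigl( 1 - \frac{\delta}{m} \Bigr), \]
where \( \delta = |S|/n < 1/2 \). By Lemma~\ref{fixed}, \( \sigma(1 - \delta) \leq m + (s+1)(1 - \delta/m) \).
It remains to observe that \( (1 - \delta/m)/(1 - \delta) \leq 2 - 1/m \).
\end{proof}

\begin{lemma}\label{integer}
The ratio \( \sigma/s \) tends to a positive integer.
\end{lemma}
\begin{proof}
We claim that for every \( i < d \) either \( \psi_i = o(s) \) or \( b_i \Delta_i = o(k) \). If \( \psi_i/s \to 1 \), then \( b_i = o(k) \) by~\eqref{geo}.
Suppose that the limit of \( \psi_i/s \) lies strictly between \( 0 \) and \( 1 \). Take a vertex \( x \) and a line \( \ell \) at distance \( i \),
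and let \( p \) and \( p' \) be the centroids of the images of \( \ell \cap \Gamma_i(x) \) and \( \ell \cap \Gamma_{i+1}(x) \).
The image of \( \ell \) is a regular simplex with unit edges, so
\[ \|p - p'\|^2 = \frac{1}{2} \Bigl( \frac{1}{\psi_i} + \frac{1}{s + 1 - \psi_i} \Bigr) \to 0. \]
Since \( \Delta_i = 2 \langle \hat{x}, p - p' \rangle \) and \( \|\hat{x}\|^2 \leq d^2/2 \) by~\eqref{gap}, we get \( \Delta_i \to 0 \). The claim is proved.

Let \( j \) be the least index with \( b_j \Delta_j = o(k) \). It exists because \( b_d \Delta_d = 0 \), and \( j \geq 1 \) because \( b_0 \Delta_0 = k \).
By the claim, \( \psi_i = o(s) \) for \( i < j \), and so \( c_i = o(k) \) for \( i \leq j \). Equation~\eqref{rec} with \( i = j \) gives \( \sigma \rho_j = k + o(k) \).
With \( i = j - 1 \) it then gives
\[ b_{j-1} \Delta_{j-1} = k - \sigma \rho_{j-1} + o(k) = \sigma \Delta_{j-1} + o(k). \]
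By the choice of \( j \), the limit of \( \Delta_{j-1} \) is positive. Thus \( \sigma = b_{j-1} + o(k) = (m - \tau_{j-1})s + o(s) \), and \( m - \tau_{j-1} \geq 1 \) as \( b_{j-1} > 0 \).
\end{proof}

The two lemmas show that \( \sigma = s + o(s) \), so \( \eta \to 0 \) by~\eqref{eta}. As \( 2\lambda + 6 - \mu = 2s + o(s) \), Lemma~\ref{cube} yields \( \theta = b_1 - 1 \).
Since \( k \to \infty \) and \( k = O(\lambda) \), Proposition~\ref{TN} shows that \( G \) is a Johnson or a Hamming graph, a contradiction.

\subsection{The case \( \lambda, \mu = o(k) \)}

Now \( \sigma = o(k) \) by~\eqref{key}, so \( \eta \to 0 \). The graph \( G(z) \) is regular of valency \( \lambda \).
If \( \xi \) is its eigenvalue on a vector orthogonal to the constants, then the Gram matrix~\eqref{gram} has eigenvalue \( (2 - \eta + (1 - \eta)\xi)/2 \geq 0 \).
Hence \( \xi \geq -2 - o(1) \), and Proposition~\ref{linegr} applies to the components of \( G(z) \).

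In a line graph \( L(R) \), the common neighbors of two disjoint edges of \( R \) are the edges of \( R \) which meet both. We say that these edges \emph{join} the given two.
There are at most four of them.
\medskip

\textbf{Case \( \mu = 2 \) and \( \lambda \leq 2 \).} Here \( q = 2 \). By Lemma~\ref{fixed}, some fixed vertex \( x \) has fewer than two moved neighbors, and therefore none.
Let \( d(x, y) = 2 \). The two common neighbors of \( x \) and \( y \) are fixed, and have no common neighbors besides \( x \) and \( y \). So \( y \) is fixed.
Thus no neighbor of \( x \) has a moved neighbor, and by connectivity \( g \) is the identity, a contradiction.
\medskip

\textbf{Case \( \mu = 2 \) and \( \lambda \geq 3 \).} A path \( x, z, y \) is bad precisely when \( y \) is at distance two from \( x \) in \( G(z) \).
We claim that for given \( x \) and \( z \) there are \( o(k) \) such vertices \( y \). This is clear if the component of \( x \) in \( G(z) \) has at most \( 28 \) vertices,
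or is a cocktail party graph, which has \( \lambda + 2 \) vertices.

Otherwise the component is \( L(R) \), and the two ends of each edge of \( R \) have the same pair of valencies \( r \geq r' \). There are at most \( 2r(r' - 1) \) vertices \( y \) in question.
Disjoint edges of \( R \) are joined by at most \( \mu - 1 = 1 \) edges, so \( R \) has no \( 4 \)-cycles. The \( r(r' - 1) \) paths of length two starting at a vertex of valency \( r \)
therefore end in distinct vertices, all of valency \( r \). Hence \( k \geq r^2(r' - 1)/2 \), and
\[ 2r(r' - 1) \leq \min\{2r^2, 4k/r\} \leq 4k^{2/3}. \]
This proves the claim.

In particular, good paths exist, and \( b_2 = k - o(k) \) by Lemma~\ref{square}. So Lemma~\ref{cube} applies. Since \( \sigma < 2\lambda \) by~\eqref{key}, we get \( \theta = b_1 - 1 \).
By Proposition~\ref{TN}, \( G \) is a Hamming graph, a contradiction.
\medskip

\textbf{Case \( \mu \geq 3 \).} Nonadjacent vertices of \( G(z) \) have at least \( \mu - 2 \geq 1 \) common neighbors in \( G(z) \), so this graph is connected of diameter two.
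In particular, \( k \leq \lambda^2 + 1 \) and \( \lambda \to \infty \). As \( \lambda = o(k) \), Proposition~\ref{linegr} gives \( G(z) = L(R) \),
where any two disjoint edges of \( R \) are joined by \( \mu - 2 \) or \( \mu - 1 \) edges. Hence \( \mu \leq 6 \) and \( q = \lambda \).

If \( R \) is bipartite semiregular, then it is complete bipartite. Indeed, if two vertices \( \alpha, \alpha' \) in the same part had different neighborhoods,
then each would have a neighbor not adjacent to the other, and this would produce two disjoint edges not joined by any edge.

Suppose that some \( G(z) \) is not the line graph of a regular graph, so that \( G(z) = L(K_{r,r'}) \) with \( r \neq r' \) and \( r, r' \geq 2 \).
For \( x \sim z \), the common neighbors of \( x \) and \( z \) induce the disjoint union of \( K_{r-1} \) and \( K_{r'-1} \).
In the line graph of a regular graph every neighborhood splits into two cliques of equal size, so \( G(x) \) is not such a graph either.
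By connectivity, all neighborhood graphs of \( G \) are line graphs of complete bipartite graphs.
In these, any two nonadjacent vertices have exactly two common neighbors, which are nonadjacent. So the common neighbors of two vertices at distance two in \( G \)
induce a triangle-free graph of valency two. By Lemma~\ref{square}~(2) it is a \( 4 \)-cycle. Thus \( \mu = 4 \) and there are no bad paths.
Since \( \sigma < 2\lambda \), Lemma~\ref{cube} and Proposition~\ref{TN} show that \( G \) is a Johnson graph, a contradiction.

So every \( G(z) \) has the form \( L(R) \) with \( R \) regular of valency \( r = \lambda/2 + 1 \). Two distinct vertices of \( L(R) \) have at most \( \max\{r - 1, 4\} = \lambda/2 \) common neighbors.
If an automorphism of \( L(R) \) maps \( y \) to \( y' \neq y \), it moves all vertices adjacent to exactly one of \( y, y' \), and there are at least \( \lambda \) of these.
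Hence a vertex fixed by \( g \) has either no moved neighbors or at least \( \lambda \) of them. By Lemma~\ref{fixed}, the first possibility occurs.
As \( g \neq 1 \) and \( G \) is connected, there are adjacent fixed vertices \( x \) and \( z \) such that \( x \) has no moved neighbors and \( z \) has at least \( \lambda \).

Write \( G(z) = L(R) \) and \( x = \alpha\beta \), and let \( y \) be a moved neighbor of \( z \). Then \( d(x, y) = 2 \), and all common neighbors of \( x \) and \( y \) are adjacent to \( y^g \).
By Lemma~\ref{square}~(1) they form a clique. So the disjoint edges \( x \) and \( y \) of \( R \) are joined by \( \mu - 1 \geq 2 \) pairwise intersecting edges.
This forces \( \mu = 3 \). If the two joining edges met in \( \alpha \) or in \( \beta \), then \( y \) would be the only edge disjoint from \( x \) which meets both of them, and we would have \( y^g = y \).
So they are \( \alpha\omega \) and \( \beta\omega \), where \( \omega \) is an end of \( y \).

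The vertices \( \alpha \) and \( \beta \) have no other common neighbor \( \omega' \), since otherwise \( \alpha\omega \) and \( \beta\omega' \) would be joined by three edges, while \( \mu - 1 = 2 \).
Thus every moved neighbor of \( z \) is an edge of \( R \) through the same vertex \( \omega \). There are only \( r < \lambda \) such edges.
This contradiction completes the proof of Theorem~\ref{main}. \qed

\section{Proof of Theorem~\ref{taylor}}\label{sTaylor}

A Taylor graph which is not a crown graph has \( n = 2k + 2 \) vertices and is not bipartite. By Lemmas~\ref{dense} and~\ref{fixed}, a nonidentity automorphism satisfies
\[ \frac{|F|}{n} \leq \frac{q}{\sigma} = \frac{1}{2} + O(k^{-1/4}), \]
which proves the first assertion.

For the second we use the Taylor graphs of a classical family of regular two-graphs~\cite{taylor}.
Let \( r \geq 3 \), let \( Q \) be a nondegenerate quadratic form of minus type on \( \mathbb{F}_2^{2r} \) with polar form \( f \), and let \( \Omega = Q^{-1}(0) \).
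Then \( |\Omega| = 2^{2r-1} - 2^{r-1} \). For \( w \neq 0 \) we have
\[ \sum_{z \in \Omega} (-1)^{f(w,z) + Q(w)} = \frac{1}{2} \sum_{z \in \mathbb{F}_2^{2r}} (-1)^{Q(z + w)} = -2^{r-1}, \]
so exactly \( 2^{2r-2} \) vectors \( z \in \Omega \) satisfy \( f(w, z) \neq Q(w) \).

Define a graph on \( \Omega \times \mathbb{F}_2 \) by joining \( (x, a) \) and \( (y, b) \) when \( x \neq y \) and \( a + b = f(x, y) \).
It is a double cover of the complete graph on \( \Omega \). Taking \( w = x + y \) above, we see that nonadjacent vertices \( (x, a) \) and \( (y, b) \) with \( x \neq y \)
have \( 2^{2r-2} \) common neighbors. Hence it is a Taylor graph with \( \lambda = |\Omega| - 2 - 2^{2r-2} > 0 \), and in particular it is not a crown graph.

Choose \( w \) with \( Q(w) = 1 \). The transvection \( z \mapsto z + f(w, z)w \) preserves \( Q \), so it acts on the graph through the first coordinate.
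It fixes \( 2^{2r-1} \) of the \( n = 2^{2r} - 2^r \) vertices. This is more than half of them but not all, and the theorem is proved. \qed

\begin{thebibliography}{99}

\bibitem{babai1} L.~Babai, On the automorphism groups of strongly regular graphs I, Proc. 5th Innovations in Theoretical Computer Science (ITCS 2014), 359--368.

\bibitem{babai2} L.~Babai, On the automorphism groups of strongly regular graphs II, J. Algebra 421 (2015), 560--578.

\bibitem{BHK} S.~Bang, A.~Hiraki, J.~H.~Koolen, Delsarte clique graphs, European J. Combin. 28 (2007), 501--516.

\bibitem{BCN} A.~E.~Brouwer, A.~M.~Cohen, A.~Neumaier, Distance-Regular Graphs, Springer, Berlin, 1989.

\bibitem{BN} F.~C.~Bussemaker, A.~Neumaier, Exceptional graphs with smallest eigenvalue \( -2 \) and related problems, Math. Comp. 59 (1992), 583--608.

\bibitem{CGSS} P.~J.~Cameron, J.~M.~Goethals, J.~J.~Seidel, E.~E.~Shult, Line graphs, root systems, and elliptic geometry, J. Algebra 43 (1976), 305--327.

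\bibitem{feit} W.~Feit, Automorphisms of symmetric balanced incomplete block designs, Math. Z. 118 (1970), 40--49.

\bibitem{godsil88} C.~D.~Godsil, Bounding the diameter of distance-regular graphs, Combinatorica 8 (1988), 333--343.

\bibitem{GM} R.~Guralnick, K.~Magaard, On the minimal degree of a primitive permutation group, J. Algebra 207 (1998), 127--145.

\bibitem{HK} A.~Hiraki, J.~H.~Koolen, An improvement of the Ivanov bound, Ann. Comb. 2 (1998), 131--135.

\bibitem{kivvaGap} B.~Kivva, On the spectral gap and the automorphism group of distance-regular graphs, J. Combin. Theory Ser. B 149 (2021), 161--197.

\bibitem{kivvaJH} B.~Kivva, A characterization of Johnson and Hamming graphs and proof of Babai's conjecture, J. Combin. Theory Ser. B 151 (2021), 339--374.

\bibitem{KB} J.~H.~Koolen, S.~Bang, On distance-regular graphs with smallest eigenvalue at least \( -m \), J. Combin. Theory Ser. B 100 (2010), 573--584.

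\bibitem{LS} M.~W.~Liebeck, J.~Saxl, Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces, Proc. London Math. Soc. (3) 63 (1991), 266--314.

\bibitem{metsch} K.~Metsch, On a characterization of bilinear forms graphs, European J. Combin. 20 (1999), 293--306.

\bibitem{PKM} J.~Park, J.~H.~Koolen, G.~Markowsky, There are only finitely many distance-regular graphs with valency \( k \) at least three, fixed ratio \( k_2/k \) and large diameter, J. Combin. Theory Ser. B 103 (2013), 733--741.

\bibitem{PS} L.~Pyber, S.~V.~Skresanov, On the automorphism group of a distance-regular graph, J. Combin. Theory Ser. B 172 (2025), 94--114; arXiv:2312.00383.

\bibitem{taylor} D.~E.~Taylor, Regular 2-graphs, Proc. London Math. Soc. (3) 35 (1977), 257--274.

\bibitem{ter85} P.~Terwilliger, Distance-regular graphs with girth 3 or 4: I, J. Combin. Theory Ser. B 39 (1985), 265--281.

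\bibitem{ter86} P.~Terwilliger, A new feasibility condition for distance-regular graphs, Discrete Math. 61 (1986), 311--315.

\end{thebibliography}

\end{document}
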